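\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\bbE}{{\mathbb E}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\caJ}{{\mathcal J}}
\newcommand{\caK}{{\mathcal K}}
\newcommand{\caM}{{\mathcal M}}
\newcommand{\caS}{{\mathcal S}}
\newcommand{\bsx}{{\boldsymbol x}}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}

\title{A diffusive self-avoiding walk on a percolation cluster}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}
{\small
{\bf Abstract.}
The nearest-neighbor self-avoiding walk is studied in a weak quenched
environment, such as a slightly diluted lattice, in dimensions five and higher.
It is proved to have, almost surely, the exponents $\gamma=1$ and $\nu=\frac12$
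and the Brownian scaling limit of the walk without disorder. The main step is
to show that self-avoidance overcomes a small attraction between two copies of
the walk.
}

\vspace{1mm}
\noindent
{\footnotesize {\it Keywords:} Self-avoiding walk, percolation, quenched
invariance principle.

\noindent
{\it 2020 Math.\ Subj.\ Class.:} 60K37, 82B41, 82B44.}
\end{quote}

\section{Introduction}

Thanks to the lace expansion \cite{BS}, the self-avoiding walk on $\bbZ^d$ is
well understood when $d\geq5$. Hara and Slade found the asymptotic number of
walks and proved convergence to Brownian motion \cite{HS1,HS2}; see \cite{MS}
for background. What happens when bonds are removed at random is an old
question of polymer physics \cite{CK}. Le Doussal and Machta predicted that,
above four dimensions, a weak disorder leaves the large scale behavior of the
walk unchanged, while a strong one does not \cite{LM}.

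Rigorous work has mostly concerned the exponential growth rate of the number of
walks. Lacoin showed that this rate is not random on the infinite percolation
cluster, and that it is smaller than the growth rate of the mean when $d=2$
\cite{La1}, or when $d$ is large and the density is close to critical
\cite{La2}. The latter article records the case of weak dilution as a
conjecture. Chino and Sakai obtained a lower bound on the quenched
susceptibility, under the hypothesis that two averaged diagrams are finite
\cite{CS}. Diffusive behavior at weak disorder is known for directed polymers
\cite{IS,Bol,CY} and for stretched polymers \cite{IV}, whose paths have a
preferred direction. To our knowledge it has not been proved for the
self-avoiding walk in any dimension. We prove it here for all $d\geq5$.

Let $\caS_n$ be the set of $n$-step nearest-neighbor self-avoiding walks
$w=(w_0,\dots,w_n)$ with $w_0=0$, and let $c_n=|\caS_n|$. We write $P_n$ for the
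uniform measure on $\caS_n$ and $E_n$ for its expectation. The rescaled path
$X_n\in C([0,1],\bbR^d)$ is obtained by linear interpolation from
$X_n(j/n)=w_j/\sqrt n$. For $d\geq5$ there are positive constants
$A,\mu,\delta$ such that
\begin{equation}
\label{HS}
c_n=A\mu^n\bigl[1+O(n^{-1/4})\bigr],\qquad
E_n|w_n|^2=n\delta\bigl[1+O(n^{-1/5})\bigr],
\end{equation}
and $X_n$ converges in law under $P_n$ to the Brownian motion $X$ whose mean
square displacement at time 1 is $\delta$ \cite{HS1,HS2}.

The environment consists of independent, identically distributed weights
$\xi_e\geq0$ on the bonds of $\bbZ^d$, normalized by $\bbE\,\xi_e=1$. A bond is
{\it open} if $\xi_e>0$. We set
\begin{equation}
\xi(w)=\prod_{e\in w}\xi_e,\qquad Z_n=\sum_{w\in\caS_n}\xi(w),\qquad
P_n^\xi(w)=\frac{\xi(w)}{Z_n}.
\end{equation}
Percolation is the case where $\xi_e=1/p$ with probability $p$, and $\xi_e=0$
otherwise. Then $p^nZ_n$ is the number of open walks in $\caS_n$, and $P_n^\xi$
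is the uniform measure on them.

The average of $Z_n^2$ describes two walks that attract each other where they
meet. Our first result says that a small attraction of this kind costs only a
constant factor. Here $|w\cap w'|$ is the number of sites that both walks visit.

\begin{theorem}
\label{thmtwo}
Let $d\geq5$. There exist $\kappa>0$ and $C<\infty$ such that, for all $m,n$,
$$
\sum_{w\in\caS_m}\sum_{w'\in\caS_n}(1+\kappa)^{|w\cap w'|}\leq C\,c_m\,c_n .
$$
\end{theorem}

Sections \ref{seccost} and \ref{secattr} contain the proof. The theorem leads
to our main result, which concerns a fixed typical environment. We write
$\|\cdot\|_q$ for the $L^q$ norm with respect to the environment.

\begin{theorem}
\label{thmdiff}
Let $d\geq5$, $q>120$, and $0<\varepsilon<\frac1{120}-\frac1q$. There exists
$\sigma=\sigma(d,q)>0$ with the following property. If
$\|\xi_e-1\|_q\leq\sigma$, there is a random variable $W\geq0$ of mean one such
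that, almost surely on the event that the origin belongs to an infinite open
cluster,
\begin{itemize}
\item[(i)] $W>0$ and $Z_n=WA\mu^n\bigl[1+O(n^{-\varepsilon})\bigr]$;
\item[(ii)] $\sum_w|w_n|^2P_n^\xi(w)=n\delta\bigl[1+O(n^{-\varepsilon})\bigr]$;
\item[(iii)] under $P_n^\xi$, the path $X_n$ converges in law to $X$.
\end{itemize}
The constants in the error terms depend on the environment. The hypothesis
holds in particular for percolation with $p$ close enough to 1.
\end{theorem}

The diffusion constant is that of the walk without disorder. We have made no
attempt to optimize $q$ and $\varepsilon$.

Some smallness is needed in both theorems. The terms $w=w'$ show that Theorem
\ref{thmtwo} fails for $1+\kappa>\mu$. By \cite{La2}, Theorem \ref{thmdiff} (i)
fails in high dimensions when $p$ is slightly above the percolation threshold.

Self-avoidance is needed as well. The number of sites common to two simple
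random walks exceeds $t$ with probability about $\exp(-t^{1-2/d})$
\cite{KMSS,AS}, so the analogue of Theorem \ref{thmtwo} is false for every
$\kappa>0$. One therefore cannot cut the walks into pieces and just neglect the
avoidance between the pieces. We follow instead the idea with which Ueltschi
\cite{Uel} treated a single walk with attractive contacts (see also \cite{HH}).
When the pieces of a walk are allowed to overlap, new configurations appear,
and their weight can pay for the attraction. In \cite{Uel} they are produced by
moving one site of a piece onto an attracting neighbor. Our two walks do not
exclude each other, so each must pay with its own self-avoidance, and we change
whole pieces instead of single sites.

We cut both walks at $k$ common sites. Section \ref{seccost} shows that crowded
pieces rarely avoid each other, and Section \ref{secattr} that the attraction
gains little when the pieces are not crowded. In Section \ref{seclace} the lace
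expansion decouples the beginning of a walk from its large scale shape. Theorem
\ref{thmdiff} is deduced in Section \ref{secdiff}. From now on $d\geq5$, and
$C,c$ denote positive constants that depend only on $d$ and may change from
line to line.

\section{The cost of self-avoidance}
\label{seccost}

Let $z_c=1/\mu$. We write $|x|$ for the Euclidean norm,
$\br x=\max(1,|x|)$, and $B(x,r)=\{v\in\bbZ^d:|v-x|\leq r\}$. The norm and
scalar product of $\ell^2(\bbZ^d)$ are $\|\cdot\|$ and $(\cdot,\cdot)$. Let
$\Omega_{xy}$ be the set of self-avoiding walks $\gamma$ from $x$ to $y$, of
any length $|\gamma|$. We put
$G_z(x,y)=\sum_{\gamma\in\Omega_{xy}}z^{|\gamma|}$ and $G=G_{z_c}$. For
$0<z\leq z_c$,
\begin{equation}
\label{liu}
G_z(x,y)\leq C\br{x-y}^{2-d}\exp\bigl(-c\sqrt{z_c-z}\,|x-y|\bigr).
\end{equation}
This is Theorem 1.3 of Liu \cite{Liu}, combined with the fact that the inverse
correlation length is asymptotic to a multiple of $\sqrt{z_c-z}$ \cite{HS1}.
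The case $z=z_c$ is due to Hara \cite{Har}. Let $G^T$ be the part of $G$ that
comes from walks with $|\gamma|\leq T$. The choice $z=z_ce^{-1/T}$ gives
\begin{equation}
\label{short}
G^T(x,y)\leq C\br{x-y}^{2-d}e^{-c|x-y|/\sqrt T}\qquad(T\geq1).
\end{equation}

The Green function $g(x,y)$ of the simple random walk lies between two
positive multiples of $\br{x-y}^{2-d}$. We fix $C_0\geq1$ such that
$G\leq C_0g$, and define
\begin{equation}
\lambda_{xy}(\gamma)=\frac{z_c^{|\gamma|}}{C_0\,g(x,y)},\qquad
\rho_{xy}(v)=\frac{g(x,v)\,g(v,y)}{g(x,y)}.
\end{equation}
Thus $\lambda_{xy}$ is a measure on $\Omega_{xy}$ of mass at most one. If
$|v-x|\leq|v-y|$, then $\br{v-y}$ is at least $\br{v-x}$ and at least
$\frac12\br{x-y}$. This and the symmetric statement give
\begin{equation}
\label{3G}
\rho_{xy}(v)\leq C\bigl[\psi(v-x)+\psi(v-y)\bigr],\qquad
\psi(v)=\br v^{2-d}\min\Bigl(1,\frac{\br{x-y}}{\br v}\Bigr)^{d-2}.
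\end{equation}
Since $d\geq5$, we have $\|\rho_{xy}\|\leq C$ for all $x,y$, equal or not.

Let $\bsx=(x_1,\dots,x_k)$ be a sequence of distinct nonzero sites, and
$x_0=0$. We abbreviate $\Omega_{x_{i-1}x_i}$, $\lambda_{x_{i-1}x_i}$,
$\rho_{x_{i-1}x_i}$ to $\Omega_i,\lambda_i,\rho_i$. Let $\Phi(\bsx)$ be the sum
of $z_c^{|w|}$ over the self-avoiding walks from 0 to $x_k$ that visit
$x_1,\dots,x_k$ in this order. The {\it cost} $H(\bsx)\in[0,\infty]$ is defined
by
\begin{equation}
\label{defH}
\Phi(\bsx)=C_0^k\,g(\bsx)\,e^{-H(\bsx)},\qquad
g(\bsx)=\prod_{i=1}^kg(x_{i-1},x_i).
\end{equation}
In other words, $e^{-H(\bsx)}$ is the mass, under
$\lambda_1\otimes\dots\otimes\lambda_k$, of the families of pieces
$(\gamma_1,\dots,\gamma_k)$ whose concatenation is self-avoiding. The aim of
this section is to show that a moderate cost prevents most pieces from being
crowded.

\begin{proposition}
\label{propcost}
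If $H(\bsx)<\infty$ and $h\geq1$, there is a set $I\subset\{1,\dots,k\}$ such
that
$$
|I|\leq\frac{H(\bsx)+3k}h,\qquad
\Bigl\|\sum_{i\notin I}\rho_i\Bigr\|^2\leq Ch^8k .
$$
\end{proposition}

We need two lemmas. The first says that a piece rarely hurries away from its
endpoints, and that two pieces rarely share many sites.

\begin{lemma}
\label{lempiece}
Let $u\geq1$.
\begin{itemize}
\item[(i)] If $1\leq r\leq|x-y|$, then
$\lambda_{xy}\bigl(|\gamma\cap B(x,r)|<r^2/u^2\bigr)\leq Ce^{-cu}$. The same
holds with $B(y,r)$.
\item[(ii)] With $N=|\gamma\cap\gamma'|$,
$$
\int N\,1_{\{N>u^2\}}\,d\lambda_{xy}(\gamma)\,d\lambda_{x'y'}(\gamma')
\leq Ce^{-cu}\,(\rho_{xy},\rho_{x'y'}).
$$
\end{itemize}
\end{lemma}

\begin{proof}
(i) Put $T=2r^2/u^2$. The event is empty if $T\leq2$, so let $T>2$. By
\eqref{short}, the walks with $|\gamma|\leq T$ have mass at most $Ce^{-cu}$. A
longer walk in the event visits more than $T/2$ sites outside $B(x,r)$ by time
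$T$. We cut it at one of these sites and use \eqref{short} and \eqref{3G}. The
mass of such walks is at most
$$
\frac2T\sum_{v\notin B(x,r)}\frac{G^T(x,v)\,G(v,y)}{C_0\,g(x,y)}
\leq\frac CT\,e^{-cu}\sum_ve^{-c|v-x|/\sqrt T}
\bigl[\br{v-x}^{2-d}+\br{v-y}^{2-d}\bigr].
$$
For any $a$ we have $\sum_ve^{-c|v-x|/\sqrt T}\br{v-a}^{2-d}\leq CT$. Indeed,
the sites of $B(a,\sqrt T)$ contribute at most $CT$, and the others at most
$T^{1-d/2}\cdot CT^{d/2}$. This proves the claim at $x$. Reversing the walks
gives it at $y$.

(ii) For an integer $p\geq1$, write $N^p$ as a sum over $v_1,\dots,v_p$ of the
indicator that both walks visit all these sites. We cut each walk at the $v_i$.
There are $p!$ orders for each walk, and each pair of orders contributes at
most $C_0^{2p}/[g(x,y)g(x',y')]$ times a product of two chains of Green
functions. Let $a,b$ be the neighbors of $v_p$ in the first chain, and $a',b'$
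those in the second. Then
$$
\sum_{v_p}g(a,v_p)g(v_p,b)\,g(a',v_p)g(v_p,b')
=g(a,b)g(a',b')\,(\rho_{ab},\rho_{a'b'})\leq Cg(a,b)g(a',b').
$$
So $v_p$ can be removed from both chains at the price of a constant. After
removing $v_p,\dots,v_2$ we find
$$
\int N^p\,d\lambda_{xy}\,d\lambda_{x'y'}\leq
C_1^p\,(p!)^2\,(\rho_{xy},\rho_{x'y'}).
$$
The left side of (ii) is therefore at most
$u^2(C_1p^2/u^2)^p(\rho_{xy},\rho_{x'y'})$. It remains to take
$p=\max(1,\lfloor u/(e\sqrt{C_1})\rfloor)$.
\end{proof}

The second lemma says that crowded pieces keep meeting, even after each one has
been conditioned on an event of mass $e^{-h}$.

\begin{lemma}
\label{lemmeet}
Let $h\geq1$ and $J\subset\{1,\dots,k\}$. For $i\in J$, let $\nu_i$ be a
probability measure on $\Omega_i$ with $\nu_i\leq e^h\lambda_i$. Then
$$
\Bigl\|\sum_{i\in J}\rho_i\Bigr\|^2\leq
Ch^6\sum_{i,j\in J}\nu_i\otimes\nu_j(\gamma\cap\gamma'\neq\emptyset).
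$$
\end{lemma}

\begin{proof}
Put $\rho=\sum_{i\in J}\rho_i$, $f_i(v)=\nu_i(v\in\gamma)$, and
$f=\sum_{i\in J}f_i$. Let $\caM\rho(v)$ be the supremum over $s\geq1$ of the
average of $\rho$ on $B(v,s)$. We claim that
\begin{equation}
\label{domin}
(\rho,\rho_i)\leq Ch^2\,(\caM\rho,f_i)\qquad(i\in J).
\end{equation}

Let $x$ be either endpoint of the $i$th piece, and define the integer
$\ell\geq0$ by $2^\ell\leq|x_i-x_{i-1}|<2^{\ell+1}$. If $u$ is a large enough
multiple of $h$, the event of Lemma \ref{lempiece} (i) has probability at most
$\frac12$ under $\nu_i$. Hence
\begin{equation}
\label{mass}
\sum_{v\in B(x,2^n)}f_i(v)\geq c\,h^{-2}4^n\qquad(0\leq n\leq\ell).
\end{equation}
Let $a_n$ be the supremum over $s\geq2^n$ of the average of $\rho$ on $B(x,s)$.
This sequence is nonincreasing. Let $\psi$ be the function in \eqref{3G} for
the pair $x_{i-1},x_i$. Summing over dyadic shells and using $d-2>2$, we get
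\begin{equation}
\label{shells}
\sum_v\rho(v)\psi(v-x)\leq C\sum_{n\geq0}4^n\min(1,2^{\ell-n})^{d-2}a_n
\leq C\sum_{n=0}^\ell4^na_n .
\end{equation}
If $v\in B(x,2^n)$ and $s\geq2^n$, then $B(x,s)\subset B(v,2s)$, so that
$\caM\rho(v)\geq ca_n$. For $n\leq\ell$ write $a_n=b_n+\dots+b_\ell$, with all
$b_n\geq0$. Then $\caM\rho\geq c\sum_{n\leq\ell}b_n1_{B(x,2^n)}$, and
\eqref{mass} gives
$$
(\caM\rho,f_i)\geq c\,h^{-2}\sum_{n=0}^\ell4^nb_n
\geq\tfrac34\,c\,h^{-2}\sum_{n=0}^\ell4^na_n .
$$
Together with \eqref{shells} at both endpoints and \eqref{3G}, this proves
\eqref{domin}.

We sum \eqref{domin} over $i$ and use the Hardy--Littlewood inequality
$\|\caM\rho\|\leq C\|\rho\|$. The result is $\|\rho\|^2\leq C_2h^4\|f\|^2$. On
the other hand, Lemma \ref{lempiece} (ii) shows that for every $u\geq1$,
$$
\|f\|^2=\sum_{i,j\in J}\int N\,d\nu_i\,d\nu_j
\leq u^2\sum_{i,j\in J}\nu_i\otimes\nu_j(N\geq1)+Ce^{2h-cu}\|\rho\|^2 .
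$$
We take for $u$ a multiple of $h$ so large that
$C_2h^4\cdot Ce^{2h-cu}\leq\frac12$ for all $h\geq1$. The lemma follows, since
$\|\rho\|$ is finite.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propcost}]
We use a weighted form of the algorithm of Kleitman and Winston for counting
independent sets in a graph \cite{KW,Sam}. Choose finite sets
$\Omega_i'\subset\Omega_i$ such that the self-avoiding families in
$\prod_i\Omega_i'$ have mass at least $\frac12e^{-H(\bsx)}$. Fix an order on
the pairs $(i,\gamma)$ with $\gamma\in\Omega_i'$.

The input is one of these families, $(\gamma_1,\dots,\gamma_k)$. The algorithm
updates a set $F$ of indices and sets $U_i$ of walks, starting from
$F=\emptyset$ and $U_i=\Omega_i'$. At each stage we put
$$
J=\{i\notin F:\lambda_i(U_i)\geq e^{-h}\},\qquad
\nu_i=\frac{\lambda_i(\,\cdot\,\cap U_i)}{\lambda_i(U_i)}\quad(i\in J).
$$
We look for the first pair $(i,\gamma)$, with $i\in J$ and $\gamma\in U_i$,
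such that
\begin{equation}
\label{degree}
\sum_{j\in J:\,|j-i|\geq2}\nu_j(\gamma':\gamma'\cap\gamma\neq\emptyset)\geq2h^2 .
\end{equation}
If there is none, we stop. Otherwise we do the following and repeat.
\begin{itemize}
\item If $\gamma\neq\gamma_i$, we remove $\gamma$ from $U_i$.
\item If $\gamma=\gamma_i$, we add $i$ to $F$. For each $j$ in the sum
\eqref{degree}, we remove from $U_j$ all walks that meet $\gamma$.
\end{itemize}
The algorithm stops because the sets are finite. Pieces of the input that are
not consecutive are disjoint, so $\gamma_j\in U_j$ for all $j$ at all times.

Consider $\sum_{j=1}^k\min\bigl(h+1,-\log\lambda_j(U_j)\bigr)$. This number
lies in $[0,2hk]$ and never decreases. When an index is added to $F$, the term
of each $j$ in \eqref{degree} grows by at least the corresponding probability,
because that term was at most $h$ and $-\log(1-t)\geq t$. The sum thus grows by
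at least $2h^2$. Hence $|F|\leq k/h$.

At the end \eqref{degree} fails for all pairs, so that
$\sum_{i,j\in J}\nu_i\otimes\nu_j(\gamma\cap\gamma'\neq\emptyset)\leq(2h^2+3)k$.
Lemma \ref{lemmeet} then gives $\|\sum_{i\in J}\rho_i\|^2\leq Ch^8k$.

Let $D$ be the set of indices that end up neither in $F$ nor in $J$. It remains
to find an input for which $D$ is small. Call the final set $F$, together with
$(\gamma_i)_{i\in F}$, the {\it record} of the input. The record determines the
whole run, since an examined pair $(i,\gamma)$ satisfies $\gamma=\gamma_i$ if
and only if it appears in the record. In particular it determines $D$ and the
final sets $U_j$. The inputs with a given record therefore have mass at most
$e^{-h|D|}\prod_{i\in F}\lambda_i(\gamma_i)$. For each of the $2^k$ possible
sets $F$, these products sum to at most one. Hence
$$
\tfrac12e^{-H(\bsx)}\leq2^k\,e^{-h\min|D|},
$$
the minimum being over all inputs. Some input thus has $h|D|\leq H(\bsx)+2k$,
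and we take $I=F\cup D$ for this input.
\end{proof}

\section{The attraction between two walks}
\label{secattr}

Two walks may visit their common sites in different orders. For a permutation
$\tau$ of $\{1,\dots,k\}$ we write
$\bsx^\tau=(x_{\tau(1)},\dots,x_{\tau(k)})$. The danger is the sum over the
$k!$ permutations. The next proposition shows that this sum gains only a power
of $m$ per site, when the cost per site is at most $m$.

\begin{proposition}
\label{propattr}
For all integers $k,m\geq1$,
$$
\sum_{\substack{\bsx,\tau\\H(\bsx)\leq mk,\;H(\bsx^\tau)\leq mk}}
g(\bsx)\,g(\bsx^\tau)\leq(Cm^{72})^k .
$$
\end{proposition}

\begin{proof}
Let $H(\bsx)\leq mk$. For each $l\geq1$ we apply Proposition \ref{propcost}
with $h=8m2^l$, and get a set of at most $k2^{-l-1}$ indices. For $j\geq1$ let
$I_j(\bsx)$ be the union of these sets over $l\geq j$, and let
$I_0(\bsx)=\{1,\dots,k\}$. These choices are made once for each $\bsx$. The
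sets $I_j(\bsx)$ decrease with $j$, and
\begin{equation}
\label{levels}
|I_j(\bsx)|\leq k2^{-j},\qquad
\Bigl\|\sum_{i\notin I_j(\bsx)}\rho_i\Bigr\|^2\leq C(m2^j)^8k .
\end{equation}

Let $Y,Y'$ be independent infinite simple random walks from the origin. A
{\it marking} is a set $M$ of $k$ pairs of times $(s,s')$ with $Y_s=Y'_{s'}$,
such that the $k$ corresponding sites are distinct and nonzero. Listing these
sites by increasing $s$ gives a sequence $\bsx$, and listing them by increasing
$s'$ gives $\bsx^\tau$. We call $(\bsx,\tau)$ the type of $M$, and we consider
only the types that occur in the proposition. Let $s_1<\dots<s_k$ and
$s_1'<\dots<s_k'$ be the marked times of the two walks, and $s_0=s_0'=0$. We
define
\begin{gather*}
T_j=\bigcup_{i\in I_j(\bsx)}[s_{i-1},s_i],\qquad
T_j'=\bigcup_{i\in I_j(\bsx^\tau)}[s'_{i-1},s'_i],\\
R_j=\bigl\{(t,t'):Y_t=Y'_{t'},\ t\notin T_j,\ t'\notin T_j'\bigr\}.
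\end{gather*}
A marking is {\it regular} if $|R_j|\leq r_j$ for all $j\geq1$, where
$r_j=C_3(m2^j)^9k$ and $C_3\geq4$ is chosen next.

Fix a type. The expected number of markings of this type is
$g(\bsx)g(\bsx^\tau)$. Summing over these markings, averaging over $Y,Y'$, and
dividing by $g(\bsx)g(\bsx^\tau)$ defines a probability measure on the triples
$(Y,Y',M)$. Under it the two walks, each with its marked times, are
independent. By the Markov property, the mean number of visits of $Y$ to $v$ is
$\rho_i(v)$ during $[s_{i-1},s_i]$, and $g(x_k,v)$ during $[s_k,\infty)$. The
mean number of visits to $v$ at times outside $T_j$ is therefore at most
$$
g(x_k,v)+\sum_{i\notin I_j(\bsx)}\rho_i(v),
$$
and similarly for $Y'$. By \eqref{levels} and the Cauchy--Schwarz inequality,
the mean of $|R_j|$ is at most $C(m2^j)^8k$. If $C_3$ is large, Markov's
inequality shows that $|R_j|>r_j$ has probability at most $2^{-j-1}$. So the
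marking is regular with probability at least $\frac12$. Summing over types, we
see that the sum in the proposition is at most twice the expected number of
regular markings.

We now bound this number for fixed $Y,Y'$. Put $M_j=M\setminus R_j$. Each
interval $[s_{i-1},s_i]$ or $[s'_{i-1},s'_i]$ contains at most two marked
times, so $|M_j|\leq n_j$, where $n_j=4k2^{-j}$. The sets $M_j$ decrease from
$M_0=M$, and $M_j,T_j,T_j'$ are all empty once $2^j>k$. We count the possible
triples $(M_j,T_j,T_j')$ of regular markings by descending induction on $j$.

Suppose that the triple of index $j+1$ is given. It determines $R_{j+1}$, which
has at most $r_{j+1}$ elements and contains $M_j\setminus M_{j+1}$. For real
$0<n\leq r$, a set with at most $r$ elements has at most
$(n/r)^{-n}(1+n/r)^r\leq(er/n)^n$ subsets of size at most $n$. So there are at
most $(er_{j+1}/n_j)^{n_j}$ choices for $M_j$. Next, the time 0 and the first
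coordinates of $M_j$ delimit $|M_j|$ consecutive closed intervals, and $T_j$ is
a union of some of them. This leaves at most $2^{n_j}$ choices for $T_j$, and
as many for $T_j'$. Since $\sum_{j\geq0}n_j=\sum_{j\geq0}jn_j=8k$, the number
of regular markings is at most
$$
\prod_{j\geq0}\Bigl(\frac{4e\,r_{j+1}}{n_j}\Bigr)^{n_j}
\leq\prod_{j\geq0}\bigl(Cm^92^{10j}\bigr)^{n_j}\leq(Cm^{72})^k .
$$
This proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmtwo}]
We group the pairs $(\bsx,\tau)$ of finite cost according to the least integer
$m\geq1$ such that $H(\bsx)$ and $H(\bsx^\tau)$ are both at most $mk$. By
\eqref{defH} and Proposition \ref{propattr},
\begin{equation}
\label{key}
\sum_{\bsx,\tau}\Phi(\bsx)\,\Phi(\bsx^\tau)
\leq C_0^{2k}\sum_{m\geq1}\bigl(Cm^{72}e^{1-m}\bigr)^k\leq C_4^k .
\end{equation}
This is where the attraction, which gives $m^{72}$, loses against the
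self-avoidance, which gives $e^{-m}$.

By \eqref{HS} we have $c_{n-l}/c_n\leq Cz_c^l$ for $0\leq l\leq n$. Cutting a
walk at $x_k$, we see that it visits $x_1,\dots,x_k$ in this order with
$P_n$-probability at most $C\Phi(\bsx)$, for every $n$. Now
$$
(1+\kappa)^{|w\cap w'|}=(1+\kappa)\sum_{S\subset(w\cap w')\setminus\{0\}}
\kappa^{|S|}.
$$
By \eqref{key}, its mean for two independent uniform walks of any lengths is at
most $C(1+\kappa)\sum_{k\geq0}(\kappa C_4)^k$. We take $\kappa=1/(2C_4)$.
\end{proof}

\section{The lace expansion}
\label{seclace}

There is no disorder in this section. We show, with a polynomial rate, that the
first steps of a long walk are nearly independent of its rescaled path. The
method is the one used to construct the infinite self-avoiding walk
\cite{Law,HS1}.

For an arbitrary nearest-neighbor walk $w$, let $\caK[a,b]$ be the indicator
that $w[a,b]=(w_a,\dots,w_b)$ is self-avoiding. For $a<b$ let $\caJ[a,b]$ be
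the sum of $\prod_{st\in\Gamma}(-1_{\{w_s=w_t\}})$ over the graphs $\Gamma$ on
$\{a,\dots,b\}$ whose edges, seen as open intervals $(s,t)$, cover $(a,b)$. We
put $\caJ[a,a]=1$. For each integer $\ell\in[0,n]$,
\begin{equation}
\label{KJK}
\caK[0,n]=\sum_{a,b}\caK[0,a]\,\caJ[a,b]\,\caK[b,n],
\end{equation}
where either $a=b=\ell$ or $0\leq a<\ell<b\leq n$ \cite[Section 5.2]{MS}. To
see this, expand $\caK[0,n]=\prod_{s<t}(1-1_{\{w_s=w_t\}})$ as a sum over
graphs, and isolate the component that passes over $\ell$. We call $\ell$ the
cutting time.

Let $\pi_l$ and $\bar\pi_l$ be the sums of $z_c^l\caJ[0,l]$ and of
$z_c^l|\caJ[0,l]|$ over all $l$-step walks from the origin. We use the
convergence of the lace expansion \cite{HS1,HS2} in the form
\begin{equation}
\label{conv}
\sum_{l\geq1}l\,\bar\pi_l<\infty,\qquad\text{whence}\qquad
\sum_{l\geq L}\bar\pi_l\leq\frac CL\quad(L\geq1).
\end{equation}
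Indeed, the standard diagrammatic estimate \cite[Section 5.4]{MS} bounds the
contribution to the first sum of the laces with $N$ edges by
$CN[\beta(1+\beta)]^{N/2}$, where $\beta=\sum_{x\neq0}G(0,x)^2$. Hara and Slade
proved that $\beta\leq0.493$ for all $d\geq5$; see also
\cite[Proposition 1.3]{Har}.

A {\it test function} is a real function $f$ on $C([0,1],\bbR^d)$ with
$|f|\leq1$ and with Lipschitz constant at most 1 for the supremum norm.

\begin{lemma}
\label{lemdec}
Let $\varphi$ be a function of the first $m\geq1$ steps of the walk, with
$|\varphi|\leq1$. Then $E_\infty\varphi=\lim_nE_n\varphi$ exists. If $f$ is a
test function and $m\leq n^{1/10}$, then
$$
\bigl|E_n[\varphi\,f(X_n)]-E_\infty\varphi\;E_nf(X_n)\bigr|\leq Cn^{-1/20}.
$$
\end{lemma}

\begin{proof}
Put $u_n=z_c^nc_n$. By \eqref{HS}, $u_n=A+O(n^{-1/4})$, and $u_n$ is bounded
away from 0 and $\infty$. We extend $\varphi$ by zero to the $m$-step walks
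that are not self-avoiding. Suppose that \eqref{KJK} is multiplied by $z_c^n$
and by a function bounded by one, and then summed over all walks. The term
$(a,b)$ is at most $u_a\bar\pi_{b-a}u_{n-b}\leq C\bar\pi_{b-a}$ in absolute
value. By \eqref{conv}, $\sum_{a,b}\bar\pi_{b-a}\leq C$ for every cutting time.

We first cut at time $m$. This gives
$u_nE_n\varphi=\sum_{b=m}^n\alpha_bu_{n-b}$, with coefficients $\alpha_b$ that
do not depend on $n$. They satisfy $\sum_b|\alpha_b|\leq C$, and
$\sum_{b>n/2}|\alpha_b|\leq Cm/n$ when $n\geq4m$. So the limit exists, it
equals $\sum_b\alpha_b$, and
\begin{equation}
\label{infinite}
|E_n\varphi-E_\infty\varphi|\leq C\bigl(m/n+n^{-1/4}\bigr)\qquad(n\geq m).
\end{equation}

For the second claim we may assume that $t=n^{1/10}$ is large. We cut at time
$\lfloor t^3\rfloor$. By \eqref{conv}, the terms with $a<t^2$ add up to
$O(t^2/t^3)$, and those with $b>t^4$ to $O(t^3/t^4)$. In each remaining term
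$\varphi$ depends only on $w[0,a]$. Let $\tilde w$ be $w[b,n]$, translated so
as to start at the origin. Since steps have length one, the distance between
$X_n(w)$ and $X_{n-b}(\tilde w)$ is at most $Cb/\sqrt n\leq C/t$. We replace
the first path by the second in the argument of $f$. The sums over the three
parts of the walk then factorize, and
$$
u_nE_n[\varphi\,f(X_n)]=\sum_{\substack{a,b\\a\geq t^2,\;b\leq t^4}}
(u_aE_a\varphi)\;\pi_{b-a}\;\bigl(u_{n-b}E_{n-b}f(X_{n-b})\bigr)+O(1/t).
$$
By \eqref{infinite}, $E_a\varphi=E_\infty\varphi+O(t^{-1/2})$ in this sum. We
conclude by comparing with the same formula for $\varphi=1$.
\end{proof}

\section{The diffusive behavior}
\label{secdiff}

For directed polymers, a bound on two attracting paths is the basis of the
second moment method \cite{IS,Bol}. Here $Z_n/c_n$ is not a martingale in $n$,
and we obtain almost sure statements from higher moments.

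Let $q\geq2$ and $\theta=4(q-1)\|\xi_e-1\|_q^2$. For a finite set $F$ of bonds,
let $\bar\xi_F=\prod_{e\in F}(\xi_e-1)$. Every finite sum with real
coefficients satisfies the hypercontractive inequality
\begin{equation}
\label{hyper}
\Bigl\|\sum_Fa_F\,\bar\xi_F\Bigr\|_q^2\leq\sum_F\theta^{|F|}a_F^2 .
\end{equation}
This is standard \cite{Bon,MOO}, and we recall why. Let $\xi_e'$ be an
independent copy of $\xi_e$. Jensen's inequality, and Bonami's two-point
inequality for the sign of $\xi_e-\xi_e'$, give for real $a,b$
$$
\|a+b(\xi_e-1)\|_q^2\leq\|a+b(\xi_e-\xi_e')\|_q^2
\leq\|a^2+(q-1)b^2(\xi_e-\xi_e')^2\|_{q/2}\leq a^2+\theta b^2 .
$$
If $(U,V)$ is independent of $\xi_e$, Minkowski's inequality then yields
$\|U+V(\xi_e-1)\|_q^2\leq\|U\|_q^2+\theta\|V\|_q^2$. Induction on the number of
bonds gives \eqref{hyper}.

We choose $\sigma(d,q)$ so that $\|\xi_e-1\|_q\leq\sigma$ implies
$(1+\theta)^2\leq1+\kappa$, with $\kappa$ as in Theorem \ref{thmtwo}.

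\begin{proposition}
\label{proprate}
Let $q\geq2$ and $\|\xi_e-1\|_q\leq\sigma(d,q)$. There is a random variable
$W\geq0$ of mean one such that, for all test functions $f$ and all $n\geq1$,
$$
\bigl\|E_n[f(X_n)\,\xi(w)]-W\,E_nf(X_n)\bigr\|_q\leq Cn^{-1/120}.
$$
\end{proposition}

\begin{proof}
We first remove the disorder from the late part of the walk. We claim that
for $1\leq m\leq n$,
\begin{equation}
\label{late}
\bigl\|E_n\bigl[f(X_n)\bigl(\xi(w)-\xi(w[0,m])\bigr)\bigr]\bigr\|_q
\leq Cm^{-1/12}.
\end{equation}
We have $\xi(w)=\sum_{F\subset w}\bar\xi_F$. The coefficient of $\bar\xi_F$ in
\eqref{late} is therefore at most $P_n(F\subset w,\ F\not\subset w[0,m])$ in
absolute value. Two self-avoiding walks have no more common bonds than common
sites. By \eqref{hyper}, the square of the left side of \eqref{late} is at most
$$
E_n\otimes E_n\bigl[(1+\theta)^{|w\cap w'|}\,
1_{\{w[m,n]\cap w'\neq\emptyset\}}\bigr]
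\leq C\,\bigl[P_n\otimes P_n(w[m,n]\cap w'\neq\emptyset)\bigr]^{1/2},
$$
where we used the Cauchy--Schwarz inequality and Theorem \ref{thmtwo}. Cutting
a walk at each of its sites shows that
$\sum_{\gamma\in\Omega_{0v}}|\gamma|\,z_c^{|\gamma|}\leq\sum_yG(0,y)G(y,v)
\leq C$. Since $c_{n-l}/c_n\leq Cz_c^l$, it follows that
$$
P_n(v\in w)\leq C\br v^{2-d},\qquad
P_n(v\in w[m,n])\leq C\min\bigl(\br v^{2-d},1/m\bigr).
$$
We sum the product of these bounds over $v$, separating $|v|\leq m^{1/3}$ from
$|v|>m^{1/3}$. The result is at most $Cm^{-1/3}$, and \eqref{late} follows.

Let $W_m=E_\infty\,\xi(w[0,m])$. We use \eqref{late} with $f=1$ for $m$ and for
$m'\geq m$, and let $n\to\infty$. This gives $\|W_{m'}-W_m\|_q\leq Cm^{-1/12}$.
So $W_m$ has a limit $W\geq0$ in $L^q$, of mean one, and
\begin{equation}
\label{Wm}
\|W-W_m\|_q\leq Cm^{-1/12}.
\end{equation}

Finally let $m=\lfloor n^{1/10}\rfloor$, and for $\eta\in\caS_m$ put
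$$
\zeta(\eta)=E_n\bigl[f(X_n)\,1_{\{w[0,m]=\eta\}}\bigr]
-E_\infty1_{\{w[0,m]=\eta\}}\;E_nf(X_n).
$$
Lemma \ref{lemdec}, with the sign of $\zeta$ as $\varphi$, gives
$\sum_\eta|\zeta(\eta)|\leq Cn^{-1/20}$. Also $|\zeta(\eta)|\leq C/c_m$,
because $c_{l-m}/c_l\leq C/c_m$ for all $l\geq m$. We use \eqref{hyper}, the
Cauchy--Schwarz inequality and Theorem \ref{thmtwo} once more, and get
$$
\Bigl\|\sum_\eta\zeta(\eta)\,\xi(\eta)\Bigr\|_q^2
\leq\sum_{\eta,\eta'}|\zeta(\eta)\zeta(\eta')|\,(1+\theta)^{|\eta\cap\eta'|}
\leq C\sum_\eta|\zeta(\eta)|\leq Cn^{-1/20}.
$$
The sum on the left equals $E_n[f(X_n)\xi(w[0,m])]-W_mE_nf(X_n)$. Together with
\eqref{late} and \eqref{Wm}, this proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmdiff}]
Fix $\varepsilon'$ with $\varepsilon<\varepsilon'<\frac1{120}-\frac1q$, and let
$(f_n)$ be a deterministic sequence of test functions. The series
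$\sum_nn^{-q(1/120-\varepsilon')}$ converges. Proposition \ref{proprate},
Markov's inequality and the Borel--Cantelli lemma thus show that, almost
surely,
\begin{equation}
\label{as}
E_n[f_n(X_n)\,\xi(w)]=W\,E_nf_n(X_n)+O(n^{-\varepsilon'}).
\end{equation}
In particular $Z_n/c_n=W+O(n^{-\varepsilon'})$.

(i) It remains to prove that $W>0$. Let $Z_n(x)$ be the total weight of the
$n$-step self-avoiding walks from $x$, and $Z_n(x,y)$ that of those ending at
$y$. Almost surely $W(x)=\lim_nZ_n(x)/c_n$ exists for all $x$. Also
$\sum_lz_c^lZ_l(x,y)$ is almost surely finite for all $x,y$, since its mean is
$G(x,y)$. Let $e=\{x,y\}$ be an open bond. A walk from $x$ either misses $y$,
and can then be preceded by $e$, or it can be cut at $y$. Hence
$$
Z_n(x)\leq\xi_e^{-1}Z_{n+1}(y)+\sum_{l=1}^nZ_l(x,y)\,Z_{n-l}(y).
$$
We multiply by $z_c^n$ and use dominated convergence: if $W(y)=0$, then
$W(x)=0$. So the set of sites with $W(x)>0$ is a union of open clusters, and it
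clearly contains no finite cluster. It is almost surely nonempty, by ergodicity
and because $\bbE\,W=1$. The infinite open cluster is unique \cite{AKN}, so
this set is the infinite cluster.

(ii) Let $R=(\log n)^2$. For large $n$, the function
$f_n(X_n)=R^{-2}\min(|X_n(1)|^2,R^2)$ is a test function. The remainder
$$
\Delta_n=E_n\bigl[\bigl(|X_n(1)|^2-R^2f_n(X_n)\bigr)\,\xi(w)\bigr]
$$
is nonnegative, and its mean is the same expression without $\xi(w)$. By
\eqref{short}, this mean is at most
$nP_n(|w_n|>R\sqrt n)\leq Cn^{d+1}e^{-cR}=O(n^{-3})$. Hence
$\sum_nn\Delta_n<\infty$ almost surely. With \eqref{as} we obtain
$$
E_n\bigl[|X_n(1)|^2\,\xi(w)\bigr]=W\,E_n|X_n(1)|^2+O(R^2n^{-\varepsilon'}).
$$
We divide by $Z_n/c_n$ and use \eqref{HS}.

(iii) For a fixed test function $f$, \eqref{as} and the theorem of Hara and
Slade show that
$$
\sum_wf(X_n)\,P_n^\xi(w)=\frac{E_n[f(X_n)\,\xi(w)]}{Z_n/c_n}
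$$
converges to the mean of $f(X)$, almost surely on $\{W>0\}$. Since
$C([0,1],\bbR^d)$ is separable, countably many test functions suffice to
determine convergence in law. This completes the proof.
\end{proof}

\end{document}
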